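\documentclass[a4paper,fleqn,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\dC{{\mathbb C}}\def\dZ{{\mathbb Z}}
\def\cE{{\mathcal E}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}\def\cT{{\mathcal T}}\def\cP{{\mathcal P}}
\def\cK{{\mathcal K}}\def\cV{{\mathcal V}}\def\sC{{\mathsf C}}
\def\dist{\operatorname{dist}}\def\diag{\operatorname{diag}}
\def\tr{\operatorname{tr}}\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Pad\'e conjecture for entire functions]
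{A counterexample to the Baker--Gammel--Wills conjecture for entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The link between complex Jacobi matrices and Pad\'e approximants is
usually exploited in order to prove convergence. Here it is used in the
opposite direction. We construct an entire function such that, for all
large $n$, the $n$th diagonal Pad\'e approximant has a pole $w_n$, with
$w_n\to0$. Thus the Baker--Gammel--Wills conjecture is false for entire
functions, even if uniform convergence of a subsequence is only required
in some neighborhood of the origin.

The proof has two parts. The Toda flow in complex time produces periodic
Jacobi matrices with a tiny spectrum whose entries are everywhere large
and locally almost constant. A Riemann--Hilbert argument then shows that
the poles created by joining such matrices can be moved away without
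losing the spurious poles of the approximants.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_1}

Complex Jacobi matrices are the natural spectral framework for diagonal
Pad\'e approximation. If a function holomorphic at infinity has an
expansion
\[
 f(z)=\cfrac{c_0}{z-b_0-\cfrac{c_1}{z-b_1-\cdots}},
\]
then the convergents are its diagonal Pad\'e approximants, and their
poles are eigenvalues of finite sections of a tridiagonal matrix. If
this matrix is bounded, then every point of its resolvent set has a
neighborhood in which a subsequence of the convergents converges
uniformly. This is due to Ambroladze \cite{AM} in the real case and to
Beckermann \cite{B99} in the complex case. Beckermann, Derevyagin and
Zhedanov \cite[Theorem~3.5]{BDZ} extended it to linear pencils and
rational interpolants. The hypothesis in these results concerns the
matrix. The classical question is what survives if one only makes a
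hypothesis on the function.

\begin{definition}[\cite{BGM}]
Let $F$ be holomorphic at $0$. Its diagonal Pad\'e approximant $[n/n]_F$
is the ratio $P/Q$ of two polynomials $P$ and $Q\neq0$ of degree at most
$n$ such that $(QF-P)(w)=O(w^{2n+1})$ as $w\to0$.
\end{definition}

Baker, Gammel and Wills \cite{BGW} conjectured in 1961 that, for $F$
meromorphic in a disk centered at $0$, a subsequence of $[n/n]_F$
converges to $F$ locally uniformly in the disk, away from the poles of
$F$. Lubinsky \cite{L03} disproved this by means of the
Rogers--Ramanujan continued fraction, and Buslaev \cite{Bus} gave a
holomorphic counterexample. In both examples the function has non-polar
singularities in the finite plane, and the approximants do converge near
the origin. Lubinsky \cite[Section~1]{L03} raised the problem of finding
an example without uniform convergence in any neighborhood of $0$.

The case of entire functions was left open by these works, see
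\cite{L14,L18}, and there was reason to expect a positive answer. For
entire $F$ the whole sequence converges in capacity \cite{Nu,Po},
although it may diverge at every point $w\neq0$ \cite{Wa}. The conjecture
holds if the Taylor coefficients decrease fast enough, and for a set of
entire functions of the second category \cite{L85}. Moreover, for any
function holomorphic at $0$ there is a subsequence along which the origin
attracts a zero proportion of the poles \cite{L95}.

The goal of this paper is to show that the answer is negative.

\begin{theorem}\label{main}
There exists an entire function $F$ such that, for all sufficiently large
$n$, the approximant $[n/n]_F$ has a pole $w_n$, and $w_n\to0$. In
particular, no subsequence of $[n/n]_F$ converges uniformly in any
neighborhood of the origin.
\end{theorem}

The remainder of the paper is organized as follows. In \S\ref{sec_2} we
give a criterion for spurious poles. It applies when the entries of a
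Jacobi matrix are locally almost constant and large. In \S\ref{sec_3} we
show that this is compatible with an arbitrarily small spectrum. That
non-constant complex periodic operators can have the free spectrum goes
back to Gasymov \cite{Ga}, see also \cite{Sa,Pa}; our task is to
superpose this phenomenon on many scales. For this we use the solution of
the Toda lattice by factorization \cite{Sy,DLT}, a contraction in the
Wiener algebra of the kind used by Duchon and Robert \cite{DR}, and the
idea, familiar from \cite{FG}, of pushing a point outwards along discs
tangent to level sets.

Passing slowly from one of these matrices to the next leaves poles
behind, and an entire function must not have any. In \S\ref{sec_5} we
remove them one at a time, by a version of Runge's pole pushing during
which every approximant keeps a spurious pole. This needs the asymptotics
of a family of orthogonal polynomials, obtained in \S\ref{sec_4} by the
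Riemann--Hilbert method \cite{FIK,DKMVZ}. Theorem~\ref{main} is proved in
\S\ref{sec_6}.

Throughout we work at infinity. We denote by $e_1,e_2$ the canonical
vectors of $\dC^2$, and write
\[
 \sigma_3=\diag(1,-1),\qquad \phi^{\sigma_3}=\diag(\phi,1/\phi),\qquad
 \cE(f)=\mat{1}{f}{0}{1}.
\]

\section{Periodic Jacobi matrices and spurious poles}\label{sec_2}

In this section we reduce the existence of spurious poles to a property
of periodic Jacobi matrices.

\subsection{Frames}
By a Jacobi matrix we mean a sequence $J=(J_n)=(b_n,c_n)_{n\in\dZ}$ with
$c_n\ne0$. Its recurrence relation and transfer matrices are
\[
 y_{n+1}=(z-b_n)y_n-c_ny_{n-1},\qquad L_n(z)=\mat{z-b_n}{-c_n}{1}{0}.
\]
For $X=(b,a)\in\dC\times\dC^*$ we denote by $J_X$ the constant sequence
$(b,a^2)$, and by $I_X$ the segment with endpoints $b\pm2a$.

Let $J$ have period $m$, and put
$W=(c_0\cdots c_{m-1})^{-1/2}L_{m-1}\cdots L_0\in SL_2(\dC[z])$. The
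spectrum of $J$ is the set where $\tr W\in[-2,2]$; that of $J_X$ is
$I_X$. Suppose that the spectrum lies in $|z|<\delta$. For
$|z|\geq\delta$ the eigenvalues of $W$ are $\Lambda^{\pm1}$, where
$|\Lambda|>1$ and $\Lambda$ has a pole of order $m$ at infinity. They
give a growing solution $y^+_n$ and a decaying solution $y_n^-$. The
ratios $\chi_n^+=y^+_{n-1}/y^+_n$ and $\chi_n^-=y_n^-/y^-_{n-1}$ satisfy
\begin{equation}\label{ric}
 \chi^+_{n+1}=\frac1{z-b_n-c_n\chi_n^+},\qquad
 \chi_n^-=\frac{c_n}{z-b_n-\chi^-_{n+1}} .
\end{equation}
For $|z|\ge\varrho$, with $\varrho$ depending only on a bound for the
entries, these maps are uniform contractions of the disk of radius $1/2$.
Hence $\chi_n^\pm$ are holomorphic and bounded by $1/2$ there. They
converge uniformly if the Jacobi matrices converge entrywise and
boundedly, whatever their periods are.

Let $\Pi_n$ be the projection onto $(\chi_n^-,1)^\top$ along
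$(1,\chi_n^+)^\top$. It is holomorphic for $|z|\ge\delta$, and
\begin{equation}\label{Pi}
 L_n\Pi_n=\Pi_{n+1}L_n,\qquad
 \Pi_n=\mat0001+\frac1z\mat{0}{c_n}{-1}{0}+O(z^{-2}).
\end{equation}
The solution of $\cM'=[\Pi_0',\Pi_0]\cM$ with $\cM(\infty)=I$ will be
called the \emph{frame} of $J$. It is holomorphic for $|z|\geq\delta$
including infinity, depends continuously on $J$, and satisfies
\[
 \det \cM=1,\qquad W\cM=\cM\Lambda^{\sigma_3}.
\]
The frame does not change if $m$ is replaced by a multiple, that is, $W$
by a power.

\subsection{A criterion for spurious poles}
With a function $f$ holomorphic at infinity we associate the function
\begin{equation}\label{g}
 g(x)=e^xf(x^3)-\widetilde g(x),
\end{equation}
where $\widetilde g$ is the entire function for which $g(\infty)=0$. The
purpose of this transformation will become clear in the proof of
Proposition~\ref{montel}.

\begin{definition}\label{spur}
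An order $\nu$ is called $r$-spurious for $f$ if every polynomial
$Q\ne0$ of degree at most $\nu$, such that $Qg-P=O(x^{-\nu-1})$ at
infinity for some polynomial $P$, has a zero in $|x|>r$.
\end{definition}

Cancelling common factors of $P$ and $Q$ preserves these conditions.
Hence, if $\nu$ is $r$-spurious, the approximant $[\nu/\nu]$ of $g(1/w)$
has a pole in $|w|<1/r$. By Hurwitz's theorem applied to normalized
polynomials $Q$, a given order remains $r$-spurious under small uniform
perturbations of $f$ in a fixed neighborhood of infinity. We refer to
this fact as \emph{openness}.

\begin{definition}
A periodic Jacobi matrix with spectrum in $|z|<r^3$ has property $P(r)$
if the following holds. Whenever $l\in\dZ$ and $(A,B)\neq0$ is a pair of
entire functions with
\begin{equation}\label{AB}
 (A,B)\cM(x^3)=(e^x\alpha,\beta),\qquad
 \alpha=O(x^{6+l}),\quad\beta=O(x^{6-l})\quad(x\to\infty),
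\end{equation}
the function $\alpha$ does not vanish identically and has a zero in
$r<|x|<\infty$.
\end{definition}

\begin{proposition}\label{crit}
Consider a compact family of $m$-periodic Jacobi matrices with property
$P(r)$. There is an $\eta>0$ with the following property. Let $f$ be
holomorphic for $|z|\ge r^3$ including infinity, let $\rho\neq0$ be a
polynomial of degree at most one, and suppose that for some
$T\in SL_2(\dC[z])$
\begin{equation}\label{control}
 T\,\cE(\rho^2f)=\cN\,\Phi^{\sigma_3},\qquad \|\cN-\cM\|\le\eta
 \qquad(|z|\geq r^3).
\end{equation}
Here $\cM$ is the frame of a member of the family, and $\Phi$ is
holomorphic and zero-free for $r^3\le|z|<\infty$ with a pole of order $n$
at infinity. Then all orders $\nu$ with $|\nu-3n|\le3m+3$ are
$r$-spurious for $f$.
\end{proposition}
\begin{proof}
Let $P,Q$ be as in Definition~\ref{spur}, and evaluate $\rho,T,\cN,\Phi$
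at $z=x^3$. The row $(A,B)=(e^xQ,-\rho^2(Q\widetilde g+P))T^{-1}$ is
entire, and
\[
 (A,B)\cN=\bigl(e^xQ/\Phi,\ \rho^2(Qg-P)\Phi\bigr)=:(e^x\alpha,\beta).
\]
The functions $\alpha,\beta$ are holomorphic for $r\le|x|<\infty$ and
satisfy the bounds in \eqref{AB} with $l=\nu-3n$. Normalize by
$\max_{|x|\le r}(|A|+|B|)=1$. Then $\alpha,\beta$ are uniformly bounded
on $|x|=r$. By the maximum principle they are uniformly bounded on each
larger circle, and hence so are $A,B$.

If the assertion failed along a sequence with $\eta\to0$, we would thus
obtain in the limit a nonzero solution of \eqref{AB}. By $P(r)$ and
Hurwitz's theorem, $Q$ would eventually have a zero in $|x|>r$, a
contradiction.
\end{proof}

\subsection{Locally constant entries}

\begin{proposition}\label{montel}
Let $\cK\subset\dC\times\dC^*$ be a compact set such that every $I_X$,
$X\in\cK$, has an endpoint of modulus greater than $r^3$. There are
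$N,\eta>0$ such that a periodic Jacobi matrix $J$ with spectrum in
$|z|<r^3$ has property $P(r)$, provided that for each $n$ there is an
$X\in\cK$ with
\[
 |J_k-(J_X)_k|\le\eta\qquad\text{for }|k-n|\le N .
\]
\end{proposition}
\begin{proof}
Suppose that there is a sequence of counterexamples $(J,l,A,B)$ with
$N\to\infty$ and $\eta\to0$. Put $n=\lfloor l/3\rfloor$, and multiply
$(A,B)$ on the right by the inverse of the transfer matrix from site $0$
to site $n$. The new row, again called $(A,B)$, is entire, and
$Ay_n^++By^+_{n-1}=e^x\alpha$. Here and below the argument of $y^\pm$ and
$\chi^\pm$ is $x^3$, and $y^\pm$ are normalized by the frame. Dividing by
$y_n^+$ and by $y^-_{n-1}$, we get for $|x|^3\ge\varrho$
\begin{equation}\label{AB2}
 A+B\chi_n^+=e^x\alpha_1,\qquad A\chi_n^-+B=\beta_1,\qquad
 \alpha_1,\beta_1=O(x^8),
\end{equation}
with $\alpha_1,\beta_1$ holomorphic. As in the preceding proof, we may
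normalize and pass to a subsequence along which $(A,B)$ converges locally
uniformly to a nonzero entire row $(A_*,B_*)$. We may also assume that
$J$, shifted by $n$, tends to some $J_X$ with $X=(b,a)\in\cK$. Then
$\chi_n^+\to\chi$ and $\chi_n^-\to a^2\chi$, where
\begin{equation}\label{quad}
 a^2\chi^2-(x^3-b)\chi+1=0,
\end{equation}
and \eqref{AB2} holds in the limit. The discriminant of \eqref{quad} has
a simple zero $x_0$ in $D=\{r<|x|<\infty\}$. In particular $\chi$ is not
meromorphic in $\dC$, so that neither of the limits of $\alpha_1,\beta_1$
vanishes identically. Thus eventually $\alpha\not\equiv0$, and so
$\alpha$ has no zero in $D$.

Let $\omega=e^{2\pi i/3}$. The three functions $(A_*/B_*)(\omega^jx)$ are
distinct. Otherwise $A_*/B_*$ would be invariant under $x\mapsto\omega x$.
So would be the limit of $e^x\alpha_1/\beta_1$, by \eqref{AB2}, and
$e^{(\omega-1)x}$ would be meromorphic at infinity.

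Since $\alpha$ has no zero in $D$, the meromorphic function
$\chi_n^+(x^3)$ omits in $D$ the three values $-(A/B)(\omega^jx)$. Let $Z$
be the discrete set where two of their limits coincide. By Montel's
theorem, applied after a M\"obius map sending the three values to
$0,1,\infty$, the functions $\chi_n^+(x^3)$ form a normal family in the
domain $D\setminus Z$. A limit function is a meromorphic solution of
\eqref{quad} in $D\setminus Z$. This is impossible on a small circle
around $x_0$.
\end{proof}

\section{Small spectrum and large entries}\label{sec_3}

The aim of this section is to prove the following result.

\begin{theorem}\label{family}
There are periodic Jacobi matrices $J(\kappa)$, $\kappa\ge1$, with
spectrum $[-\frac1{10\kappa},\frac1{10\kappa}]$ such that, for each
integer $i\geq1$, the matrices $J(\kappa)$ with $i\le\kappa\le i+1$ have
a common period, depend continuously on $\kappa$, and have property
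$P(i+1)$.
\end{theorem}

\subsection{The Toda flow through its singularities}
The Toda equations are
\begin{equation}\label{toda}
 \dot b_n=c_{n+1}-c_n,\qquad \dot c_n=c_n(b_n-b_{n-1}).
\end{equation}
Complex solutions may blow up, so we define the flow by factorization.
Let $J$ be periodic and $t\in\dC$. We call $J$ \emph{$t$-regular at $n$}
if there is a matrix $H_n$, holomorphic for $|z|\ge\varrho$ with
$H_n(\infty)=I$, such that $G_n=H_ne^{-tz\Pi_n}$ extends to an entire
function. By Liouville's theorem $\det H_n=1$, and $H_n$ is unique.

If $J$ is $t$-regular at all $n$, then
$H_{n+1}L_nH_n^{-1}=G_{n+1}L_nG_n^{-1}$ is entire. Expanding it at
infinity gives
\[
 H_{n+1}L_nH_n^{-1}=\mat{z-\widetilde b_n}{-\gamma_n}{\gamma_n'}{0},
 \qquad\gamma_n\gamma_n'=c_n .
\]
The constant gauge $\diag(1,1/\gamma'_{n-1})$ turns these into the
transfer matrices of
$\cT_tJ:=(\widetilde b_n,\gamma_n\gamma'_{n-1})_{n\in\dZ}$.

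\begin{lemma}\label{flow}
\textup{(i)} If $\cT_tJ$ is defined, it has the same period and spectrum
as $J$. Moreover $\cT_s\cT_tJ$ is defined if and only if $\cT_{s+t}J$ is,
and then they coincide.

\textup{(ii)} If $J(\cdot)$ is a periodic solution of \eqref{toda} along
a path from $0$ to $t$, then $\cT_tJ(0)=J(t)$.

\textup{(iii)} Let periodic matrices $J^k$ converge entrywise and
boundedly to a periodic $J$, let $t_k\to t$, and let $\cT_tJ$ be defined.
Then, for each $n$, the matrix $J^k$ is eventually $t_k$-regular at $n$,
and the $n$th entry of $\cT_{t_k}J^k$, computed from $H_{n-1},H_n,H_{n+1}$,
tends to that of $\cT_tJ$.
\end{lemma}
\begin{proof}
The new monodromy is conjugate to the old one. Up to the constant gauge,
the new projection is
$\widetilde\Pi_n=H_n\Pi_nH_n^{-1}=G_n\Pi_nG_n^{-1}$, so that
$e^{-sz\widetilde\Pi_n}=H_ne^{-(s+t)z\Pi_n}G_n^{-1}$. This gives (i).

Equations \eqref{toda} are equivalent to $\dot L_n=K_{n+1}L_n-L_nK_n$
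with $K_n=\left(\begin{smallmatrix}0&-c_n\\1&b_{n-1}-z\end{smallmatrix}\right)$.
Let $\dot G_n=K_nG_n$, $G_n(0)=I$. Then $G_n$ is entire in $z$, and
$H_n=G_ne^{tz\Pi_n(0)}$ satisfies $\dot H_n=(K_n+z\Pi_n(t))H_n$. By
\eqref{Pi} the coefficient is holomorphic at infinity, with value
$\diag(0,b_{n-1})$. Thus $H_n(\infty)^{-1}H_n$ is the required factor,
and (ii) follows.

Finally, the projections $\Pi_n$ converge uniformly for $|z|\ge\varrho$,
and such a factorization persists under small perturbations, by a Neumann
series. This gives (iii).
\end{proof}

\subsection{The stable manifold of the free matrix}
For $X=(b,a)$ and a sequence $U=(u_n,\beta_n)$ we write
$X\cdot U=(b+a\beta_n,a^2e^{u_n})$. With the time $t=i\tau/a$, equations
\eqref{toda} become
\begin{equation}\label{toda2}
 u_n'=i(\beta_n-\beta_{n-1}),\qquad\beta_n'=i(e^{u_{n+1}}-e^{u_n}).
\end{equation}
For an $M$-periodic sequence $u_n=\sum_{k=0}^{M-1}\hat u_ke^{2\pi ikn/M}$
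put $\|u\|=\sum|\hat u_k|$. For sequences depending on $\tau$ we use the
algebra norms
\[
 \nn{u}=\sum_kw_k\sup_\tau e^{\mu\Re\tau}|\hat u_k(\tau)| .
\]
Here $\tau$ ranges over $[0,\infty)$ or over the sector
$\Sigma=\{|\arg\tau|\le\pi/4\}$. The weights are $w_k=1$ or
$w_k=1+\dist(k,M\dZ)$, and $\mu=0$ or $\mu=\sin(\pi/M)$. The \emph{plain}
norm is the one with the first choice in each case. The \emph{data} of
$U(\tau)$ are the numbers
\[
 \psi_k=\tfrac12\bigl(\hat u_k(0)+e^{-\pi ik/M}\hat\beta_k(0)\bigr),
 \qquad 1\le k\le M-1 .
\]

\begin{lemma}\label{LP}
If $\sum|\psi_k|\le1/10$, then \eqref{toda2} has an $M$-periodic
holomorphic solution $U^\psi$ in $\Sigma$ with data $\psi$ and mean zero.
In each of the above norms, $U^\psi$ is a Lipschitz function of $\psi$ on
the ball $\sum w_k|\psi_k|\le1/10$, with an absolute constant, and
$U^0=0$.

Moreover, let $Y(\tau)$, $\tau\ge0$, have plain norm at most $1/10$, tend
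to zero as $\tau\to\infty$, and satisfy \eqref{toda2} up to an error
$E(\tau)$. If $\psi$ are the data of $Y$, then in the plain norm
\begin{equation}\label{shadow}
 \nn{Y-U^\psi}\le C\int_0^\infty\|E(\tau)\|\,d\tau
\end{equation}
with an absolute constant $C$.
\end{lemma}
\begin{proof}
Put $s=2\sin(\pi k/M)$, $\hat v_k=e^{-\pi ik/M}\hat\beta_k$ and
$\mathsf N=e^u-1-u$. For $k\neq0$ the equations read
$\hat u_k'=-s\hat v_k$, $\hat v_k'=-s(\hat u_k+\hat{\mathsf N}_k)$. Their
bounded solutions are given by
\begin{equation}\label{int}
 \hat u_k=e^{-s\tau}\psi_k-I_k^--I_k^+,\qquad
 \hat v_k=e^{-s\tau}\psi_k-I_k^-+I_k^+,
\end{equation}
where
\[
 I_k^-=\frac s2\int_0^\tau e^{-s(\tau-\sigma)}\hat{\mathsf N}_k(\sigma)\,d\sigma,
 \qquad
 I_k^+=\frac s2\int_0^\infty e^{-s\sigma}\hat{\mathsf N}_k(\tau+\sigma)\,d\sigma .
\]
We set $\hat u_0=\hat\beta_0=0$. Since $\mu\le s/2$, we have
$\nn{I^-}+\nn{I^+}\le(\sqrt2+\frac12)\nn{\mathsf N}$. As
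$2(e^{1/5}-1)<1/2$, the first equation in \eqref{int} defines a
contraction with constant $1/2$ of the ball $\nn u\le1/5$, for each of the
norms. This proves the first part.

The coefficients of $Y$ satisfy \eqref{int}, and the conditions for
$k=0$, up to errors bounded by $C\int_0^\infty|\hat E_k|\,d\tau$. Hence
\eqref{shadow} follows from the same contraction.
\end{proof}

Since $U^\psi(\tau)\to0$ and the flow preserves the characteristic
polynomial of the monodromy, $X\cdot U^\psi(0)$ has spectrum $I_X$.

\subsection{Adding one scale}
We equip $\dC\times\dC^*$ with the distance $d$ of the complete metric
$(|db|^2+|da|^2)/|a|^2$, and put
\[
 \Psi_\lambda(X)=|b|^2+\lambda|a|^2 .
\]
A family $J(X,\kappa)$ of $m$-periodic matrices, with $(X,\kappa)$ in a
compact set $\cP$, will be called \emph{stable} if
\[
 J(X,\kappa)=\cT_{-i\tau_0/a}\bigl(X\cdot U^{\psi(X,\kappa)}(0)\bigr)
\]
for some constant $\tau_0\ge0$ and data $\psi(X,\kappa)$ of norm at most
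$1/10$, continuous on $\cP$ and uniformly Lipschitz in $X$. Such a family
is continuous, and $J(X,\kappa)$ has spectrum $I_X$. The family $J_X$ is
stable, with $\psi=0$.

\begin{proposition}\label{step}
There are absolute constants $\epsilon_*,C_0>0$ such that the following
holds. Let $J$ be a stable family on $\cP$, let $\lambda\ge1$, and let
$\epsilon=\epsilon(\kappa)\in[0,\epsilon_*]$ be continuous. Let $\cP'$ be
a compact set such that $(X,\kappa)\in\cP'$ and $d(X,X')\le C_0\epsilon$
imply $(X',\kappa)\in\cP$.

Then for any $N,\eta>0$ there is a stable family $J'$ on $\cP'$ with
$J'=J$ wherever $\epsilon=0$, and with the following property. For each
$(X,\kappa)\in\cP'$ and $n\in\dZ$ there is an $X'=(b',a')$ with
$d(X,X')\le C_0\epsilon$ and $|a'/a-1|\le1/10$ such that
\begin{gather}
 \Psi_\lambda(X')\ge(1-C_0\epsilon^3-\eta)\Psi_\lambda(X)+2\epsilon^2|a|^2,
 \label{gain}\\
 |J'(X,\kappa)_k-J(X',\kappa)_k|\le\eta\qquad\text{for }|k-n|\le N.
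 \label{close}
\end{gather}
\end{proposition}
\begin{proof}
The period of $J'$ will be $M=Km$, where $m$ is the period of $J$ and $K$
is large.

\emph{Step 1: a slow wave.} Put $p=\lambda|a|^2$, $q=2\bar ba$ and
$\nu=(p^2+|q|^2)^{1/2}$, so that $|a|^2\le\nu\le2\Psi_\lambda(X)$. Let
\[
 x=(p-\bar q)/\nu,\qquad y=-(p+\bar q)/\nu,\qquad |x|^2+|y|^2=2 .
\]
Let $S=(u,\beta)$ be the solution of Lemma~\ref{LP} whose only nonzero
data are $\psi_1=\epsilon x$, $\psi_{M-1}=\epsilon y$,
$\psi_2=\epsilon^2x_2$ and $\psi_{M-2}=\epsilon^2y_2$. Here $x_2,y_2$ are
bounded and will be chosen below. The norm with weights
$1+\dist(k,M\dZ)$ and equations \eqref{toda2} give
\begin{equation}\label{slow}
 \nn S\le C\epsilon,\qquad
 |S_{n+1}(\tau)-S_n(\tau)|+|S_n'(\tau)|\le C/M .
\end{equation}
Write $\theta=2\pi n/M$. One iteration of \eqref{int} gives, at $\tau=0$
and up to errors $O(\epsilon^3+1/M)$,
\begin{align*}
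 u_n&=\epsilon(xe^{i\theta}+ye^{-i\theta})
 +\epsilon^2\bigl((x_2-\tfrac{x^2}8)e^{2i\theta}+(y_2-\tfrac{y^2}8)e^{-2i\theta}\bigr),\\
 \beta_n&=\epsilon(xe^{i\theta}-ye^{-i\theta})
 +\epsilon^2\bigl((x_2+\tfrac{x^2}8)e^{2i\theta}-(y_2+\tfrac{y^2}8)e^{-2i\theta}\bigr).
\end{align*}
For $X_n=(b+a\beta_n(0),ae^{u_n(0)/2})$ we have
\[
 \Psi_\lambda(X_n)-\Psi_\lambda(X)
 =\Re(q\beta_n)+|a|^2|\beta_n|^2+p(e^{\Re u_n}-1).
\]
The coefficient of $\epsilon$ vanishes, because
$(p+q)x+(p-\bar q)\bar y=0$. That of $\epsilon^2$ is
\[
 2|a|^2+\tfrac p4|x+\bar y|^2
 +\Re\bigl[(B+(p+q)x_2+(p-\bar q)\bar y_2)e^{2i\theta}\bigr],
\]
where $B$ is a smooth function of $X$ with $|B|\le C\nu$. We cancel the
last term by taking $x_2=-B(p+\bar q)/(2\nu^2)$ and
$\bar y_2=-B(p-q)/(2\nu^2)$. The remainder is $O(\nu(\epsilon^3+1/M))$.
Thus, for large $M$, the points $X'=X_n$ satisfy all the requirements
except possibly \eqref{close}.

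\emph{Step 2: inserting the old family.} From now on constants may depend
on the family $J$, but not on $M$ or on the number $\tau_1$ below. Let
$d(X,X')\le C_0\epsilon$, and let $\sigma\ge4\tau_0$ be real. For small
$\epsilon_*$ the point $\tau'=\sigma a'/a-\tau_0$ lies in $\Sigma$ and
$\Re\tau'\ge\sigma/2$. By Lemma~\ref{flow},
\[
 \cT_{i\sigma/a}J(X',\kappa)=X'\cdot U^{\psi(X',\kappa)}(\tau')
 =X\cdot\bigl(\xi'+\cV(X';\cdot,\sigma)\bigr).
\]
Here $\xi'=(2\log(a'/a),(b'-b)/a)$, and $\cV$ is obtained from
$U^{\psi(X',\kappa)}(\tau')$ by multiplying its second component by
$a'/a$. The sequence $\xi'+\cV$ is an $m$-periodic solution of
\eqref{toda2} in the variable $\sigma$. By Lemma~\ref{LP} with
$\mu=\sin(\pi/m)$, the functions $\cV$ and $\partial_\sigma\cV$, as well
as their Lipschitz constants in $X'$, are $O(e^{-c\sigma})$ for some
$c>0$.

For $\tau_1\geq4\tau_0$ put
\[
 V_n(\tau)=\cV(X_n;n,\tau_1+\tau),\qquad Y=S+V .
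\]
Parseval's identity and the Cauchy--Schwarz inequality show that any
$M$-periodic sequence $h$ satisfies
\[
 \|h\|\le\sqrt M\max|h_n|,\qquad
 \|h\|\le C_m\bigl(\max|h_n|+K\max|h_{n+m}-h_n|\bigr).
\]
The second bound and \eqref{slow} give
$\nn V\le\int_0^\infty\|V'\|\,d\tau\le Ce^{-c\tau_1}$ in the plain norm.
We fix $\tau_1$, independently of $M$, so that $\nn Y\le1/10$.

Let $E$ be the error of $Y$ in \eqref{toda2}. Both $S$ and
$S_n(0)+\cV(X_n;\cdot,\tau_1+\tau)$ are exact solutions. Hence $E_n$
arises only from replacing $X_n$ by $X_{n\pm1}$ in $\cV$, and from
replacing $e^{u_n(0)}$ by $e^{u_n(\tau)}$ or $e^{u_{n+1}(\tau)}$ in terms
containing a factor $O(|\cV|)$. By \eqref{slow},
\[
 |E_n(\tau)|\le C(1+\tau)e^{-c\tau}/M,\qquad\text{so that}\qquad
 \int_0^\infty\|E\|\,d\tau\le CM^{-1/2}.
\]
Let $\psi'(X,\kappa)$ be the data of $Y$. They are continuous, and
Lipschitz in $X$. By \eqref{shadow},
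$\|U^{\psi'}(0)-Y(0)\|\le CM^{-1/2}$.

\emph{Step 3: flowing back.} By construction, the $n$th entry of
$X\cdot Y(0)$ is the $n$th entry of $\cT_{i\tau_1/a}J(X_n,\kappa)$. We
claim that for large $M$
\[
 J'(X,\kappa):=\cT_{-i\tau_1/a}\bigl(X\cdot U^{\psi'}(0)\bigr)
\]
is defined and satisfies \eqref{close} with $X'=X_n$. Otherwise,
regularity at $n$ or \eqref{close} fails along a sequence
$(M,X,\kappa,n)$ with $M\to\infty$. Shift by a multiple of $m$ so that
$0\le n<m$, and pass to a subsequence along which $X$, $\kappa$, $n$ and
$X_n$ converge, the last one to $X'$. Then $X\cdot U^{\psi'}(0)$ converges
entrywise and boundedly to $\cT_{i\tau_1/a}J(X',\kappa)$. On this matrix
$\cT_{-i\tau_1/a}$ is defined, with value $J(X',\kappa)$. This contradicts
Lemma~\ref{flow}(iii).

Finally, if $\epsilon=0$ then $S=0$ and $E=0$, so that $U^{\psi'}=Y$ and
$J'=J$.
\end{proof}

\subsection{Proof of Theorem~\ref{family}}
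Let $\epsilon_j=\epsilon_0j^{-1/2}$, where $\epsilon_0\le\epsilon_*$ is so
small that $\prod_{j\ge1}(1-(C_0+1)\epsilon_j^3)\ge1/2$. Then
$\lambda_j=1+\epsilon_1^2+\dots+\epsilon_j^2\to\infty$. Split the positive
integers into blocks $(s_{l-1},s_l]$, with $s_0=0$ and
\[
 \lambda_{s_l}/\lambda_{s_{l-1}}\ge1600\,(l+1)^8 .
\]
For $j$ in block $l$, let $\epsilon_j(\kappa)\in[0,\epsilon_j]$ be
continuous, equal to $\epsilon_j$ for $|\kappa-l|\le1/2$, and equal to $0$
for $|\kappa-l|\ge1$. Put $X_\kappa=(0,1/(20\kappa))$ and
\[
 \cP_j=\Bigl\{(X,\kappa):\ \kappa\geq1,\
 d(X,X_\kappa)\le C_0\sum\nolimits_{k>j}\epsilon_k(\kappa)\Bigr\}.
\]
Let $\cK_i$ be the compact set of all $X$ with $\Psi_1(X)\ge2(i+1)^6$ and
$(X,\kappa)\in\cP_0$ for some $\kappa\in[i,i+1]$. Since
$\max|b\pm2a|^2\ge\Psi_1(X)$, Proposition~\ref{montel} applies to $\cK_i$
with $r=i+1$. It yields numbers $N_i,\eta_i$, which do not depend on the
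periods to be chosen now.

We define families $J^j$ on $\cP_j$, starting from $J^0(X,\kappa)=J_X$.
For $j$ in block $l$ and $\kappa\le l+1$, apply Proposition~\ref{step} to
$J^{j-1}$ with $\lambda=\lambda_j$, $\epsilon=\epsilon_j(\kappa)$,
$N=\max_{i\le l}N_i$ and
$\eta=\min(\epsilon_j^3,2^{-j}\min_{i\le l}\eta_i)$. For $\kappa\ge l+1$
put $J^j(X,\kappa)=J_X$. At $\kappa=l+1$ both definitions have data
$\psi=0$, so $J^j$ is stable on each set $\cP_j\cap\{\kappa\le\kappa_0\}$.

For $\kappa\le i+1$ the matrix $J(\kappa):=J^j(X_\kappa,\kappa)$ does not
depend on $j\ge s_{i+1}$. It has the required spectrum and continuity.

It remains to verify $P(i+1)$ for $\kappa\in[i,i+1]$. Fix $n$, and apply
\eqref{close} from level $s_{i+1}$ down to level $s_{i-1}$, where the
family is $J_X$. We obtain an $X$ such that $J(\kappa)$ is within $\eta_i$
of $J_X$ at the sites $|k-n|\le N_i$.

By \eqref{gain}, in the step from level $j$ to level $j-1$ the quantity
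$\Psi_{\lambda_j}/\lambda_j$ is multiplied by at least
$1-(C_0+1)\epsilon_j^3$. If $\epsilon_j(\kappa)=\epsilon_j$, it gains the
additional factor $\lambda_j/\lambda_{j-1}$, because
\[
 \Psi_{\lambda_{j-1}}(X')=\Psi_{\lambda_j}(X')-\epsilon_j^2|a'|^2
 \quad\text{and}\quad|a'|^2\le2|a|^2 .
\]
This happens throughout one of the blocks $i$, $i+1$. The initial value
of the quantity is $(20\kappa)^{-2}$. Hence
\[
 \Psi_1(X)\ge\Psi_{\lambda_{s_{i-1}}}(X)/\lambda_{s_{i-1}}\ge2(i+1)^6 .
\]
Thus $X\in\cK_i$, and Proposition~\ref{montel} applies.\qed

\section{Orthogonal polynomials on a hairpin}\label{sec_4}

In this section we study a weight whose Cauchy transform imitates a simple
pole. The zeros of its $k$th orthogonal polynomial form a cluster which
drifts like $\log k$.

Let $y_0=2.40\ldots\in(\pi/2,\pi)$ be the first positive zero of the
Bessel function $\mathsf J_0$. Consider the polygonal arc with vertices
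$L-iy_0$, $-iy_0$, $iy_0$, $L+iy_0$, contained in the rectangle
$\Sigma_L=\{|\Im\zeta|<4,\ -1<\Re\zeta<L+1\}$. On this arc we take the
weight $\omega\Theta$, where
\[
 \omega(\zeta)=\exp(e^\zeta+t\zeta)
\]
and the \emph{field} $\Theta$ is holomorphic and zero-free in $\Sigma_L$.
We write $\pi_k$ for the monic (non-Hermitian) orthogonal polynomials, and
\[
 h_k=\frac1{2\pi i}\int\pi_k^2\,\omega\Theta\,d\zeta,\qquad
 \sC[\psi](\zeta)=\frac1{2\pi i}\int\frac{\psi(s)}{\zeta-s}\,ds .
\]
For $L=\infty$, Hankel's formula gives
$\frac1{2\pi i}\int\omega\,d\zeta=1/\Gamma(1-t)$. The Hankel determinants
of $\omega$ are therefore Wronskians of derivatives of $1/\Gamma(1-t)$.
This function satisfies no linear differential equation with constant
coefficients, so none of the determinants vanishes identically in $t$. We
fix $t$ with $|t|<1$ for which none of them vanishes.

\begin{lemma}\label{hairpin}
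There are constants $\eta_*,C>0$ such that the following holds for
$k\ge1$, $L\ge\log k+C$ and $|\Theta'/\Theta|\le\eta_*k$. The polynomials
$\pi_{k-1},\pi_k$ exist and are unique, and
$C^{-1}\le|h_k/h_{k-1}|\le C$. With $u=\zeta-\log k$, the zeros of $\pi_k$
lie in $|u|<C/2$, and
\begin{align*}
 |u\,\pi_{k-1}(\zeta)/\pi_k(\zeta)-1|&\le C/|u|&&\text{for }|u|\ge C,\\
 |u\,\pi_k(\zeta)\,\sC[\pi_k\omega\Theta](\zeta)/h_k-1|&\le C/\dist(\zeta,\Sigma_L)
 &&\text{for }\dist(\zeta,\Sigma_L)\ge1 .
\end{align*}
\end{lemma}
\begin{proof}
For $k$ in a bounded range the assertions follow from the choice of $t$.
Indeed, for small $\eta_*$ and large $L$ the moments of
$\omega\Theta/\Theta(0)$ are close to those of $\omega$, and
$\pi_k\sC[\pi_k\omega\Theta]=\sC[\pi_k^2\omega\Theta]$. So let $k$ be
large.

Put $\varkappa=2/(y_0\mathsf J_1(y_0))>0$, and in this proof shift $u$ by
the constant $\log\varkappa$, so that $e^\zeta=k\varkappa e^u$. Then
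$\omega\Theta=e^{kV(u)}$ with $|V'-\varkappa e^u|\le\eta_*+1/k$. We look
for endpoints $e_\pm$ such that, with $R=(u-e_+)(u-e_-)$,
\begin{equation}\label{ends}
 \frac1{2\pi i}\oint\frac{V'(u)}{\sqrt R}\,du=0,\qquad
 \frac1{2\pi i}\oint\frac{uV'(u)}{\sqrt R}\,du=-2 .
\end{equation}
For $V=\varkappa e^u$ and $e_\pm=b\pm iy$, the left-hand sides are
$\varkappa e^b\mathsf J_0(y)$ and
$\varkappa e^b(b\mathsf J_0(y)-y\mathsf J_1(y))$. Thus $(b,y)=(0,y_0)$ is
a nondegenerate solution. It persists under our small perturbation of
$V'$.

By \eqref{ends} there is a function $\gamma(u)=\log u+O(1/u)$, with
$\gamma'$ holomorphic off the segment $[e_-,e_+]$, such that
$\varphi=V+2\gamma-\ell$ has a derivative of the form $\sqrt R$ times a
holomorphic function. The constant $\ell$ is fixed by $\varphi(e_+)=0$.

We determine the sign of $\Psi=\Re\varphi$ in the case $V=\varkappa e^u$.
The function $\varphi''-\varphi'=2(\gamma''-\gamma')$ changes sign across
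the cut, has at most inverse square root singularities, and behaves like
$-2/u$ at infinity. Hence
\[
 \varphi''-\varphi'=-2/\sqrt{u^2+y_0^2}.
\]
In particular, $\varphi-\varphi(e_\pm)$ vanishes exactly to order $3/2$ at
$e_\pm$. Write $u=x+iy$, and let $G$ be the Green function of the
complement of the segment, with pole at infinity. Integrating, we obtain
$\Psi_x=\Psi-2G$, and therefore
\[
 \Psi(x\pm iy_0)=-2\int_0^xe^{x-s}G(s\pm iy_0)\,ds .
\]
This is negative for $x>0$, at most $-ce^x$ for $x\ge1$, and positive for
$x<0$. Also $\Psi\to+\infty$ as $x\to-\infty$, uniformly for $|y|\le y_0$.

On the right side of the cut, the even function $\psi(y)=\Psi(+0+iy)$
satisfies $\psi''+\psi=2(y_0^2-y^2)^{-1/2}$ and
$\psi(y_0)=\psi'(y_0)=0$. Since $y_0<\pi$,
\[
 \psi(y)=2\int_y^{y_0}\frac{\sin(s-y)}{\sqrt{y_0^2-s^2}}\,ds>0
 \qquad(0\le y<y_0).
\]

Thus $\Psi<0$ on two \emph{arms}, the horizontal rays from $e_\pm$ to the
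right. Moreover $\Psi>0$ on two \emph{lips} joining $e_-$ to $e_+$. One
runs just to the right of the cut. The other follows the horizontal rays
to the left and is closed by a distant vertical segment. For
$u-e_+=i\varrho e^{i\vartheta}$ with small $\varrho$, the function $\Psi$
is asymptotic to a positive multiple of $\varrho^{3/2}\sin(3\vartheta/2)$.
So the arm ($\vartheta=-\pi/2$) and the lips ($\vartheta=\pi/2$ and
$\vartheta\approx-\pi$) enter $e_+$ in three adjacent sectors of
alternating sign, with the arm in the middle. The same holds at $e_-$ by
symmetry. All this persists for the perturbed $V$, after a small
deformation of the curves. On the arms the perturbation of $\Psi$ is at
most $C(\eta_*+1/k)(1+x)$.

This is the regular one-cut situation of the steepest descent method, see
\cite{DKMVZ} or \cite[Chapter~7]{D}. Let $Y$ be the Fokas--Its--Kitaev
matrix \cite{FIK}. Its rows are, up to constant factors,
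$(\pi_j,\sC[\pi_j\omega\Theta])$ for $j=k,k-1$. Deform the arc into the
two arms and a cut between the lips, normalize by $e^{k\gamma}$, and open
the lens up to the lips. The jumps become triangular, with off-diagonal
entry $e^{k\varphi}$ on the arms and $e^{-k\varphi}$ on the lips, and
constant on the cut.

Let $N$ be the solution for the constant jump. Its diagonal entries are
$(q+q^{-1})/2$ and its off-diagonal entries are $\pm(q-q^{-1})/(2i)$,
where $q^4=(u-e_+)/(u-e_-)$. With Airy parametrices in fixed disks around
$e_\pm$, the remaining problem has jumps $I+O(1/k)$ on the two circles,
$I+O(e^{-ck})$ on the lips, and $I+O(\exp(-cke^x))$ on the arms. It is
solved by a Neumann series. Thus $Y$ exists, and outside a fixed disk
\[
 Y=e^{k\ell\sigma_3/2}\,\cR N\,e^{k(\gamma-\ell/2)\sigma_3},\qquad
 \cR=I+\frac{\cR_1}u+O\Bigl(\frac1{|u|\dist(\zeta,\Sigma_L)}\Bigr),
 \quad\cR_1=O(1/k).
\]
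The first column of $\cR N$ has no jump on the arms. It is uniformly
bounded outside the disk and equals $e_1$ at infinity. The coefficients of
$1/u$ in the off-diagonal entries of $\cR N$ have modulus
$|e_+-e_-|/4+O(1/k)$. Up to unimodular factors they equal $e^{-k\ell}h_k$
and $e^{k\ell}/h_{k-1}$. All the assertions follow.
\end{proof}

We now shrink the hairpin onto a segment $S$ issuing from a point $z_0$ in
the direction $e^{i\alpha}$. For $v>0$ and $\mu_0\ne0$ put
\[
 z=z_0+ve^{i\alpha}\zeta,\qquad L=|S|/v,\qquad
 \varpi(z)=\frac{\mu_0\Gamma(1-t)}{ve^{i\alpha}}\,\omega(\zeta),\qquad
 \mathsf c_k=z_0+ve^{i\alpha}\log k .
\]
As $v\to0$, we have $\sC[\varpi](z)\to\mu_0/(z-z_0)$ uniformly outside any
neighborhood of $S$. From now on $\pi_k$, $h_k$ and $\sC$ refer to the
variable $z$ and the weight $\varpi\Theta$.

\begin{corollary}\label{hair2}
Let $\Theta$ be holomorphic and zero-free in a fixed neighborhood of $S$,
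with $v|\Theta'/\Theta|\le\eta_*k/2$. Let $\mathsf c_k\in S$ stay at a
fixed positive distance from the far end of $S$. Then, as $v\to0$,
uniformly in $k$ and $\Theta$:

\textup{(i)} $|h_k/h_{k-1}|\asymp v^2$, and the zeros of $\pi_k$ are
within $Cv$ of $\mathsf c_k$. Moreover
$(z-\mathsf c_k)\pi_{k-1}/\pi_k\to1$ away from $\mathsf c_k$, and
$(z-\mathsf c_k)\pi_k\sC[\pi_k\varpi\Theta]/h_k\to1$ away from $S$.

\textup{(ii)} If $\Theta$ is multiplied by $e^\psi$, where $\psi$ is
holomorphic and uniformly bounded in the neighborhood, then $\pi_k$ is
multiplied by $1+o(1)$ away from $S$, and $h_k$ by
$e^{\psi(\mathsf c_k)}(1+o(1))$.
\end{corollary}
\begin{proof}
Part (i) is Lemma~\ref{hairpin}. The lemma also applies to
$\Theta e^{s\psi}$ for complex $|s|\le ck/v$. In this disk, and for $z$
away from $S$, the function $\log(\pi_k(z)/(z-\mathsf c_k)^k)$ is
holomorphic in $s$ and is $O(kv)$. By Cauchy's estimate it varies by
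$O(v^2)$ between $s=0$ and $s=1$. Finally, integrating over a fixed curve
around $S$ and using (i),
\[
 \partial_s\log h_k=\frac1{2\pi i}\oint\psi\,
 \frac{\pi_k\,\sC[\pi_k\varpi\Theta e^{s\psi}]}{h_k}\,dz
 =\psi(\mathsf c_k)+o(1).\qedhere
\]
\end{proof}

\section{Moving the poles of the function}\label{sec_5}

In this section we modify a function whose continued fraction is
eventually periodic, in such a way that all large orders remain spurious.

\subsection{Terminal functions}
Let $J$ be periodic with spectrum in $|z|<\delta$. A function $f$
holomorphic at infinity is called \emph{$J$-terminal} if $T(f,1)^\top$ is
proportional to $\cM e_2$ for some $T\in SL_2(\dC[z])$. In this case
\begin{equation}\label{term}
 T\cE(f)=\cM\mat10\xi1\phi^{\sigma_3},\qquad\phi=\det(Te_1,\cM e_2).
\end{equation}
Thus $f$ is meromorphic for $|z|\ge\delta$, and its poles there are the
zeros of $\phi$, with the same multiplicities. Replacing $T$ by $W^jT$
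multiplies $\phi$ by $\Lambda^j$ and $\xi$ by $\Lambda^{-2j}$. So we may
assume that $\xi$ is as small as we please away from the poles of $f$,
including at infinity.

\begin{definition}
Let $f$ be holomorphic for $|z|\ge\Delta$ including infinity. We call $f$
an $r$-limit of a class of functions if there is a $\nu_0$ with the
following property: $f$ is a uniform limit on $|z|\ge\Delta$ of functions
in the class, holomorphic there, for each of which all orders
$\nu\ge\nu_0$ are $r$-spurious.
\end{definition}

By openness, an $r$-limit of functions which themselves satisfy this
definition, and for which all orders $\nu\geq\nu_0$ are $r$-spurious, is
again an $r$-limit. So $r$-limits may be iterated.

In the next lemma $\|\cdot\|$ is either the supremum norm for functions
holomorphic in $|z|\ge\Delta$ including infinity, or a H\"older algebra
norm on a circle.

\begin{lemma}\label{cone}
Let $Z_j,\cM_j,A_j$ be matrix functions with determinant one, and let
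\[
 Z_{j+1}=\cM_{j+1}\Lambda_j^{\sigma_3}A_j\cM_j^{-1}Z_j,\qquad
 \|\Lambda_j^{-2}\|\le1/4,\quad\|A_j-I\|\le\theta\qquad(j\geq0),
\]
where $\theta$ is small. Suppose that $Z_0\cE(f)$ is given by
\eqref{term} with $\cM=\cM_0$, with $\phi=\phi_0$ zero-free, and with
$\xi=\xi_0$ of norm at most $\theta$. Then
$\cM_j^{-1}Z_je_1=\phi_j(1,\xi_j)^\top$, where $\|\xi_j\|\le\theta$ and
\begin{equation}\label{phi}
 \phi_{j+1}=\Lambda_j\phi_j\bigl((A_j)_{11}+(A_j)_{12}\xi_j\bigr).
\end{equation}
Moreover, there is a function $f^*$ with
\begin{equation}\label{weyl}
 Z_j\cE(f^*)=\cM_j(I+O(\theta))\phi_j^{\sigma_3},\qquad
 \|\phi_0^2(f^*-f)\|\le C\sum_j2^{-j}\|A_j-I\| .
\end{equation}
If $A_j=I$ for $j\ge j_1$, then $Z_{j_1}(f^*,1)^\top$ is proportional to
$\cM_{j_1}e_2$.
\end{lemma}
\begin{proof}
The action of $\Lambda_j^{\sigma_3}A_j$ on the slopes of vectors
$(1,\xi)^\top$ maps the ball of radius $\theta$ into itself. The action of
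its inverse on the slopes of vectors $(\xi^*,1)^\top$ is a contraction
with constant $1/2$ of the ball of radius $2\theta$, and moves the origin
by at most $2\|A_j-I\|$. Hence there is a unique orbit $\xi_j^*$ in this
ball. Put
\[
 f^*=f+\frac{\xi_0^*}{\phi_0^2(1-\xi_0\xi_0^*)} .
\]
Then $\cM_j^{-1}Z_j(f^*,1)^\top$ is proportional to $(\xi_j^*,1)^\top$,
and \eqref{weyl} follows by taking determinants.
\end{proof}

\begin{proposition}\label{transport}
Let $J(\kappa)$, $0\le\kappa\le1$, be a continuous path of Jacobi matrices
with a common period, with spectra in $|z|<\Delta<r^3$, and with property
$P(r)$. Then every $J(0)$-terminal function without poles in
$|z|\ge\Delta$ is an $r$-limit of $J(1)$-terminal functions.
\end{proposition}
\begin{proof}
Replace the period by a multiple, so that $|\Lambda|\ge2$ for
$|z|\ge\Delta$ and all $\kappa$. Let $\theta$ be small compared with the
number $\eta$ of Proposition~\ref{crit}, and fix $T$ in \eqref{term} with
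$\|\xi\|\le\theta$. Put $Z_0=T$ and $Z_{j+1}=W(\kappa_j)Z_j$, where
$\kappa_j$ increases from $\kappa_0=0$ to $1$ in small steps and then
remains equal to $1$.

Lemma~\ref{cone} applies with $A_j=\cM(\kappa_j)^{-1}\cM(\kappa_{j-1})$
and $A_0=I$. The function $f^*$ is $J(1)$-terminal, and tends to $f$ as
the step size tends to zero. The order of $\phi_j$ at infinity increases
by the period at each step. So by \eqref{weyl} and
Proposition~\ref{crit}, all orders beyond a bound depending only on $T$
are $r$-spurious for $f^*$.
\end{proof}

\subsection{Pushing one pole}
The functions obtained in Proposition~\ref{transport} have in general many
poles in the region crossed by the spectra. The next result allows us to
remove them.

\begin{proposition}\label{push}
Let $0<\delta<\delta_1<\Delta<r^3$. Let $J$ have spectrum in $|z|<\delta$
and property $P(r)$. Let $f$ be $J$-terminal, without poles in
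$|z|\ge\Delta$, and with at least one pole in $|z|\ge\delta_1$. Then $f$
is an $r$-limit of $J$-terminal functions having fewer poles than $f$ in
$|z|\ge\delta_1$, counting multiplicities.
\end{proposition}

The idea is to replace one pole by a hairpin leading into $|z|<\delta_1$.
If the hairpin is narrow, it attracts a new pole of the approximants only
rarely. Each such event is a perturbation of degree one, to which
Proposition~\ref{crit} is insensitive. A feedback on the circle
$|z|=\delta$ prevents these perturbations from accumulating.

\begin{proof}
\emph{Step 0: preparation.} We may assume that the poles of $f$ in
$|z|\ge\delta$ are simple. Indeed, apply Lemma~\ref{cone} with $Z_0=T$,
$Z_1=WBT$ and $Z_{j+1}=WZ_j$ for $j\geq1$, where $B\in SL_2(\dC)$ is close
to $I$. As in the last proof, $f$ is an $r$-limit of the resulting
functions. Their poles are the zeros of $\det(BTe_1,\cM e_2)$. These
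functions of $z$ form a linear system without base points, so the zeros
are simple for generic $B$. As $B\to I$, their number in $|z|\ge\delta_1$
does not increase.

Increasing $\delta$ slightly, we also assume that no pole lies on
$\gamma=\{|z|=\delta\}$. Let $z_0,\dots,z_s$ be the poles outside
$\gamma$, with residues $\mu_0,\dots,\mu_s$, and with $|z_0|\ge\delta_1$.
Put $\mathsf P(z)=\prod_{i=1}^s(1-z/z_i)$.

Choose a segment $S$ in $\delta<|z|<\Delta$ which issues from $z_0$ in a
direction $e^{i\alpha}$, avoids the other poles, and has an interior point
$z_*$ with $|z_*|<\delta_1$. Let $\Omega_0,\Omega_1,\dots,\Omega_s$ be the
$d$-neighborhoods of $S,z_1,\dots,z_s$. We take $d$ so small that the
$2d$-neighborhoods are disjoint and lie in $\delta<|z|<\Delta$, and that
those of $z_*$ and of the $z_i$ with $|z_i|<\delta_1$ lie in
$|z|<\delta_1$.

On $\gamma$ and on the curves $\partial\Omega_i$ we use H\"older norms of
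exponent $1/2$. We write $P_+$ and $P_-$ for the Cauchy projections on
$\gamma$ onto functions holomorphic inside, and holomorphic outside and
vanishing at infinity, respectively. Replacing $W$ by a power, we arrange
that
\begin{gather*}
 \|\Lambda^{-2}\|_\gamma\le1/4,\qquad|\Lambda|\ge4\quad(|z|\ge\delta),\\
 |\Lambda(z)(1-z/c)|\ge4\quad(|z|\ge\Delta,\ c\in S).
\end{gather*}

Next we choose a small $\theta>0$. Then we choose $T$ in \eqref{term} with
$\|\xi\|_\gamma\le\theta$ and $|\mu_i\phi'(z_i)^2|\ge2\theta^{-3}$ for
$0\leq i\leq s$. Finally we let the parameter $v$ of the weight $\varpi$
of \S\ref{sec_4} tend to zero. The constants in $O(\cdot)$ and $\asymp$
are independent of $\theta,T,v$ and $j$. The symbol $o(1)$ refers to
$v\to0$, uniformly in $j$.

\emph{Step 1: a recursion.} We construct matrices $Z_j$ with determinant
one, holomorphic inside $\gamma$ and H\"older continuous up to $\gamma$.
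We also construct integers $k_j\ge1$, and polynomials $\rho_j=1-z/p_j$,
where $p_j=\infty$ is allowed. Start with $Z_0=T$, $k_0=1$, $p_0=\infty$.

Given these objects, write $\cM^{-1}Z_je_1=\phi_j(1,\xi_j)^\top$ on
$\gamma$. Let $\phi_j^e$ be the exterior factor of $\phi_j$. This means
that $\phi_j^e$ is zero-free outside $\gamma$ and meromorphic at infinity,
and that $\phi_j/\phi_j^e$ is holomorphic and zero-free inside $\gamma$
with value $1$ at $0$. Let $q_j$ be the monic orthogonal polynomial of
degree $k_j$ for the weight $\varpi\Theta_j$, where
$\Theta_j=(\rho_j\phi_j^e\mathsf P)^2$. Put
\[
 \Phi_j=\phi_j^e\,\mathsf P\,q_j/q_j(0),\qquad
 \varepsilon_j=\log\frac{\phi_j}{\rho_j\Phi_j}.
\]
The function $\varepsilon_j$ is holomorphic inside $\gamma$ and vanishes
at $0$. Define
\begin{equation}\label{feed}
 Z_{j+1}=W\exp\bigl(-P_+(\varepsilon_j\cM\sigma_3\cM^{-1})\bigr)Z_j .
\end{equation}

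Let $H_j$ and $H_j^-$ be the quantities $h_{k_j}$ and $h_{k_j-1}$ for the
weight $\varpi(\rho_j\Phi_j/q_j)^2$, which is a constant multiple of
$\varpi\Theta_j$. The sequence $(k_j,p_j)$ runs through cycles. The cycle
with $k_j=k$ consists of four phases.
\begin{enumerate}
\item[(a)] Keep $p_j=\infty$ until $|H_j|\ge v$.
\item[(b)] Move $p_j$ from $\infty$ to $\mathsf c_k+i\theta^2e^{i\alpha}$,
in a number of steps depending only on $\theta$. The point stays outside
$\Omega_1,\dots,\Omega_s$, at distance at least $d$ from $|z|\le\delta$,
and at distance at least $\theta^2$ from $S$. The steps are so small that
$\rho_{j+1}/\rho_j=1+O(\theta)$ near $|z|\le\delta$ and at
$z_1,\dots,z_s$.
\item[(c)] Keep $p_j$ fixed until $|H_j|\ge\theta$.
\item[(d)] In one step, replace $k$ by $k+1$ and $p_j$ by $\infty$.
\end{enumerate}
We stop at the time $j_*$ just after the first step (d) in which
$\mathsf c_k$ reaches or passes $z_*$. For $j\ge j_*$ we put
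$Z_{j+1}=WZ_j$.

\emph{Step 2: estimates.} We claim that, for $j\le j_*$,
\begin{equation}\label{est}
 \|\varepsilon_j\|_\gamma+\|\xi_j\|_\gamma+|H_j|+|H_j^-|^{-1}
 +\sum_{i=1}^s|H_j^{(i)}|^{-1}=O(\theta),
\end{equation}
where $H_j^{(i)}=\mu_i\rho_j(z_i)^2\Phi_j'(z_i)^2$, and that
Corollary~\ref{hair2} applies to $\Theta_j$. We argue by induction on $j$.

For $j=0$ we have $q_0\to z-z_0$ and $\Phi_0\to\phi$. Hence
$\varepsilon_0=o(1)$, $H_0^-\to\mu_0\phi'(z_0)^2$ and
$H_0^{(i)}\to\mu_i\phi'(z_i)^2$, while $H_0\to0$. This gives \eqref{est}.

Recursion \eqref{feed} is of the form considered in Lemma~\ref{cone}, with
$A_j=I+O(\|\varepsilon_j\|)$. Put $\mathsf S=\cM\sigma_3\cM^{-1}$. The
linear part of $(A_j)_{11}$ is
\[
 -\tfrac12\tr\bigl(P_+(\varepsilon_j\mathsf S)\mathsf S\bigr)
 =-\varepsilon_j+\tfrac12\tr\bigl(P_-(\varepsilon_j\mathsf S)\mathsf S\bigr),
\]
and the last term is holomorphic outside $\gamma$. By \eqref{phi} we get
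$\phi_{j+1}^e=\Lambda\phi_j^e(1+O(\theta))$ outside $\gamma$, and
\begin{equation}\label{eps}
 \|\varepsilon_{j+1}\|\le
 C\|\varepsilon_j\|(\|\varepsilon_j\|+\|\xi_j\|)
 +\Bigl\|\log\frac{\rho_{j+1}q_{j+1}/q_{j+1}(0)}{\rho_jq_j/q_j(0)}\Bigr\| .
\end{equation}
The ratio $\Theta_{j+1}/\Theta_j$ has a logarithm which is bounded, in
terms of $\theta$, within distance $\theta^2/2$ of $S$. By
Corollary~\ref{hair2}, away from $S$ we have $q_{j+1}/q_j=1+o(1)$ in
phases (a)--(c), and $q_{j+1}/q_j=(z-\mathsf c_k)(1+o(1))$ in step (d).
In the latter case $|p_j-\mathsf c_k|=\theta^2$. So in all cases the last
term of \eqref{eps} is $O(\theta)$, with a constant independent of the
induction hypothesis. For small $\theta$ this propagates the bounds for
$\varepsilon_j$ and $\xi_j$. It also shows that
$H_{j+1}^{(i)}/H_j^{(i)}=\Lambda(z_i)^2(1+O(\theta))$, so $|H_j^{(i)}|$
increases.

By Corollary~\ref{hair2} we always have $|H_j|\asymp v^2|H_j^-|$. In
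phases (a) and (c), each step multiplies $|H_j|$ by
$|\Lambda(\mathsf c_k)|^2(1+O(\theta))\in[2,C]$. During phase (b), $|H_j|$
stays comparable with $v$, up to factors depending on $\theta$. In step
(d) we have $|H_j|\asymp\theta$, and
\[
 |H_{j+1}^-|\asymp\frac{|H_j|}{|\mathsf c_k\rho_j(\mathsf c_k)|^2}\asymp\theta^{-3}.
\]
This proves the bounds for $H_j$ and $H_j^-$.

It also shows that, for small $v$, each cycle has at most $C\log(1/v)$
steps. Therefore $j\le Ck_j\log(1/v)$, and within distance $\theta^2/2$ of
$S$
\[
 v|\Theta_j'/\Theta_j|\le v\bigl(Cj+C(\theta,T)\bigr)=o(1)\,k_j .
\]
So Corollary~\ref{hair2} continues to apply, and the induction is
complete.

We note two further consequences. First, outside $\gamma$ and $\Omega_0$,
\begin{equation}\label{growth}
 \frac{\Phi_{j+1}}{\Phi_j}=\Lambda\,(1+O(\theta))\times
 \begin{cases}1&\text{in phases (a)--(c)},\\
 1-z/\mathsf c_k&\text{in step (d)}.\end{cases}
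\end{equation}
Second, the length of the first phase (a) tends to infinity as $v\to0$,
and during this phase the last term of \eqref{eps} is $o(1)$. Hence
$\varepsilon_j\to0$ for each fixed $j$.

\emph{Step 3: gluing.} Let $f^*$ be the function on $\gamma$ given by
Lemma~\ref{cone}. By the last remark and \eqref{weyl}, $f^*\to f$ on
$\gamma$. Outside $\gamma$ define
\[
 \widetilde f=P_-f^*+\sC[\varpi]+\sum_{i=1}^s\frac{\mu_i}{z-z_i}.
\]
Then $\widetilde f\to f$ uniformly for $|z|\ge\Delta$.

Fix $j\le j_*$ and drop it from the notation. In each of the domains
$|z|<\delta,\Omega_0,\dots,\Omega_s$ we exhibit a holomorphic matrix
$\widehat Z$ with determinant one such that, on the boundary,
\begin{equation}\label{match}
 \widehat Z\,\cE(\rho^2\widetilde f)=(I+O(\theta))\,\cM\Phi^{\sigma_3}.
\end{equation}

Inside $\gamma$ take
$\widehat Z=Z\rho^{-\sigma_3}\cE(\rho^2(f^*-\widetilde f))$. This is
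holomorphic, because $f^*-\widetilde f$ extends holomorphically inside
$\gamma$. The left-hand side of \eqref{match} is
$Z\cE(f^*)\rho^{-\sigma_3}$. So \eqref{match} follows from \eqref{weyl}
and $\phi/\rho=\Phi e^{\varepsilon}$.

In $\Omega_0$ put $V=\Phi/q$, which is holomorphic and zero-free, and let
$w=\varpi\rho^2V^2$. Let $q^-$ be the monic orthogonal polynomial of degree
$k-1$ for $w$. The matrix
\[
 Y=\mat{q}{\sC[qw]}{q^-/H^-}{\sC[q^-w]/H^-}
\]
is the product of a matrix in $SL_2(\dC[z])$ and $\cE(\sC[w])$. Since
$\sC[w]-V^2\rho^2\widetilde f$ is holomorphic in $\Omega_0$, so is
\begin{equation}\label{inner}
 \widehat Z=\cM\,Y\,V^{\sigma_3}\cE(-\rho^2\widetilde f).
\end{equation}
By Corollary~\ref{hair2}(i) and \eqref{est}, we have
$Yq^{-\sigma_3}=I+O(|H|+1/|H^-|)=I+O(\theta)$ in a fixed neighborhood of
$\partial\Omega_0$. This gives \eqref{match}.

In $\Omega_i$, $i\ge1$, use \eqref{inner} with $V=\Phi/(z-z_i)$ and
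\[
 Y=\mat{z-z_i}{0}{1/H^{(i)}}{1/(z-z_i)}
 =\mat{z-z_i}{-H^{(i)}}{1/H^{(i)}}{0}\cE\Bigl(\frac{H^{(i)}}{z-z_i}\Bigr).
\]

The Cauchy operators on our fixed curves are bounded in the H\"older norm.
Hence a Neumann series yields a matrix $\cR=I+O(\theta)$, holomorphic off
the curves, with $\cR(\infty)=I$ and $\det\cR=1$, whose jumps are the
factors $I+O(\theta)$ in \eqref{match}. Then $\cR\widehat Z$ inside the
domains and $\cR\cM\Phi^{\sigma_3}\cE(-\rho^2\widetilde f)$ outside them
form a single entire matrix of polynomial growth. Thus there are
$T_j\in SL_2(\dC[z])$ such that, outside $\gamma$ and the $\Omega_i$,
\begin{equation}\label{glued}
 T_j\,\cE(\rho_j^2\widetilde f)=\cR_j\cM\Phi_j^{\sigma_3},\qquad
 \cR_j=I+O(\theta).
\end{equation}

\emph{Step 4: conclusion.} Recall that $\rho_{j_*}=1$. Define $\widehat f$
by requiring that $T_{j_*}(\widehat f,1)^\top$ be proportional to
$\cM e_2$. Its poles are the zeros of
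$\widehat\phi=\det(T_{j_*}e_1,\cM e_2)$.

By \eqref{glued}, $\widehat\phi=\Phi_{j_*}(1+O(\theta))$ outside $\gamma$
and the $\Omega_i$. By \eqref{inner} and Corollary~\ref{hair2}(i), the
same holds in $\Omega_0$ at distance at least $d$ from $z_*$. So
$\widehat f$ has exactly one pole in each $\Omega_i$, $i\geq1$, and all its
other poles lie in $|z|<\delta_1$. Hence it has fewer poles than $f$ in
$|z|\ge\delta_1$.

Comparing the definition of $\widehat f$ with \eqref{glued}, we find
\[
 (\widehat f-\widetilde f)\,\Phi_{j_*}^2
 =-\frac{(\cM^{-1}\cR_{j_*}\cM)_{12}}{(\cM^{-1}\cR_{j_*}\cM)_{11}}=O(\theta)
 \qquad(|z|\ge\Delta).
\]
By \eqref{growth}, $|\Phi_j|$ at least doubles at each step in this
region, and $j_*\to\infty$. So $\widehat f$ is $J$-terminal, and
$\widehat f\to f$ uniformly for $|z|\ge\Delta$.

If $\rho_j\ne1$, then a step (d) occurs between $j$ and $j_*$. Therefore
\eqref{growth} also gives $|\rho_j\Phi_j|\le C|\Phi_{j_*}|$ for
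$|z|\ge\Delta$ and all $j\le j_*$. Consequently
\[
 T_j\,\cE(\rho_j^2\widehat f)
 =\cR_j\cM\,\cE\bigl(\rho_j^2\Phi_j^2(\widehat f-\widetilde f)\bigr)\Phi_j^{\sigma_3}
 =(\cM+O(\theta))\Phi_j^{\sigma_3}\qquad(|z|\ge\Delta).
\]
For the matrices $W^lT_{j_*}$, $l\geq0$, the analogous relation follows
from \eqref{term}, with $\Lambda^l\widehat\phi$ in place of $\Phi_j$.

The orders at infinity of these scalar functions start from that of
$\phi$, which is independent of $v$. They increase by $m$ or $m+1$ at each
step, $m$ being the period. If $\theta$ was chosen small enough,
Proposition~\ref{crit} shows that all orders beyond a bound independent of
$v$ are $r$-spurious for $\widehat f$.
\end{proof}

\section{The entire function}\label{sec_6}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $J(\kappa)$ be the matrices of Theorem~\ref{family}, and put
$\Delta_i=1/(4i)$. We construct $J(i)$-terminal functions $f_i$ without
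poles in $|z|\ge\Delta_i$.

Let $\cM$ be the frame of $J(1)$. Multiplying a Taylor section of high
degree $n$ of $\cM e_1$ at infinity by $z^n$, we obtain a polynomial
vector $y$ for which $\det(y,\cM e_2)$ is zero-free in
$\Delta_1\le|z|<\infty$. After a small perturbation its entries are
coprime, so it is the first column of some $T\in SL_2(\dC[z])$. Let $f_1$
be the function determined by $T$ as in \eqref{term}. We remove its
polynomial part by adding a multiple of $y$ to the second column of $T$.

Suppose that $f_i$ is given. Apply Proposition~\ref{transport} on the
interval $[i,i+1]$, with $\Delta=\Delta_i$ and $r=i+1$. Then apply
Proposition~\ref{push} finitely many times, with $\delta=\Delta_{i+1}/2$
and $\delta_1=\Delta_{i+1}$. We find that $f_i$ is an $(i+1)$-limit, on
$|z|\geq\Delta_i$, of $J(i+1)$-terminal functions without poles in
$|z|\ge\Delta_{i+1}$. Let $\nu_i>\nu_{i-1}$ be a corresponding threshold.
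We take for $f_{i+1}$ one of these functions, with
\[
 |f_{i+1}-f_i|\le\eta_i\qquad(|z|\ge\Delta_i).
\]
All orders $\nu\ge\nu_i$ are then $(i+1)$-spurious for $f_{i+1}$.

The number $\eta_i\le2^{-i}$ may be chosen after $\nu_i$ is known. By
openness, we can therefore let these numbers decrease so fast that, for
every $i$, the finitely many orders $\nu_i\le\nu<\nu_{i+1}$ remain
$(i+1)$-spurious for $f=\lim f_i$.

The function $f$ is holomorphic for $z\ne0$, including infinity. So is the
function $g$ in \eqref{g}. Hence $F(w)=g(1/w)$ is entire. For
$\nu_i\le n<\nu_{i+1}$, the approximant $[n/n]_F$ has a pole in
$|w|<1/(i+1)$.
\end{proof}

\begin{remark}
By the Nuttall--Pommerenke theorem \cite{Nu,Po}, the approximants of our
function $F$ converge in capacity in the whole plane. Theorem~\ref{main}
shows that the exceptional sets in that theorem cannot be removed from any
neighborhood of the origin by passing to a subsequence. The proof relies
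on compactness at each stage, and gives no explicit bound for the growth
of $F$.\qed
\end{remark}

\end{document}
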